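\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{Th}{Theorem}[section]
\newtheorem{Prop}[Th]{Proposition}
\newtheorem{Lemma}[Th]{Lemma}
\theoremstyle{remark}
\newtheorem{Rem}[Th]{Remark}
\renewcommand{\qedsymbol}{Q.E.D.}
\def\R{{\bf R}}
\def\Z{{\bf Z}}
\def\N{{\bf N}}
\def\Q{{\bf Q}}
\def\F{{\bf F}}
\def\T{{\bf T}}
\def\J{{\cal J}}
\def\Or{{\cal O}}
\def\Sy{{\cal S}}
\def\As{{\cal A}}
\def\ve{\varepsilon}

\title{Closed characteristics on non-degenerate symmetric\\ star-shaped hypersurfaces in $\R^{2n}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
{\it We prove that every smooth non-degenerate compact star-shaped hypersurface in $\R^{2n}$ which is symmetric about the origin carries at least $\min\{n,9\}$ geometrically distinct closed characteristics. No convexity, pinching or index condition is imposed. This settles the multiplicity conjecture for such hypersurfaces when $2n\le 18$.}
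\end{abstract}

\section{Introduction and main results.}

This paper is concerned with the number of closed characteristics on centrally symmetric hypersurfaces which need not be convex. Let $n\ge2$, and let $\Sigma\subset\R^{2n}$ be a compact $C^\infty$ hypersurface which is {\bf star-shaped}, i.e., every ray from the origin meets it once and transversally. Let $H$ be the positively $2$-homogeneous function with $H^{-1}(1)=\Sigma$, and let $\varphi^t$ be the flow on $\R^{2n}$ of
\begin{equation}\label{ham}
\dot x=H_y(x,y),\qquad \dot y=-H_x(x,y).
\end{equation}
A {\bf closed characteristic} is a periodic orbit $\gamma$ of (\ref{ham}) on $\Sigma$. We identify orbits with the same image, and write $\J(\Sigma)$ for the resulting set. We denote the minimal period of $\gamma$ by $T(\gamma)$ and its $k$-th iterate by $\gamma^k$. The hypersurface is {\bf non-degenerate} if no linearized Poincar\'e map of a closed characteristic has a root of unity as an eigenvalue. In this case $\mu(\gamma^k)$ denotes the Conley--Zehnder index of $\gamma^k$ as a closed Reeb orbit, and $\Delta(\gamma)=\lim_k\mu(\gamma^k)/k$ is the mean index. When $\Sigma=-\Sigma$, we call $\gamma$ {\bf symmetric} if $\gamma$ and $-\gamma$ have the same image, and {\bf asymmetric} otherwise.

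An ellipsoid with rationally independent frequencies has exactly $n$ closed characteristics. The multiplicity conjecture (cf.\ \S1.1 of \cite{CGG1}) asserts that
\begin{equation}\label{conj}
{}^{\#}\J(\Sigma)\ge n\qquad\mbox{for every star-shaped }\Sigma\subset\R^{2n}.
\end{equation}

P. Rabinowitz \cite{Ra} proved in 1978 that $\J(\Sigma)\ne\emptyset$. The case $n=2$ of (\ref{conj}) is contained in the work \cite{CH} of D. Cristofaro-Gardiner and M. Hutchings. For positively curved convex $\Sigma$, Y. Long and C. Zhu \cite{LZ} obtained $[n/2]+1$ closed characteristics, and $n$ in the non-degenerate case. C. Liu, Y. Long and C. Zhu \cite{LLZ} obtained $n$ when such a $\Sigma$ is symmetric. E. \c Cineli, V. Ginzburg and B. G\"urel \cite{CGG1} then proved (\ref{conj}) for all dynamically convex $\Sigma$. Without convexity, M. Girardi \cite{Gi} treated symmetric hypersurfaces under a pinching condition. For non-degenerate $\Sigma$, (\ref{conj}) is known under conditions which exclude closed characteristics of certain low indices, cf.\ \cite{GK}, \cite{GGM} and \cite{DLLW}; see also \cite{FZ} for conditions on mean indices. For an arbitrary non-degenerate $\Sigma$, the lower bound $2$ is given in \cite{AGKM}.

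Our main result makes no assumption on the indices.

\begin{Th}\label{main}
Let $\Sigma\subset\R^{2n}$ be a non-degenerate star-shaped hypersurface with $\Sigma=-\Sigma$. Then
$$ {}^{\#}\J(\Sigma)\ge\min\{n,9\}. $$
In particular, (\ref{conj}) holds for these hypersurfaces whenever $n\le9$.
\end{Th}

It is an immediate consequence of the following statement, valid in all dimensions.

\begin{Th}\label{main2}
Let $\Sigma$ be as in Theorem \ref{main}, and suppose that ${}^{\#}\J(\Sigma)<n$. Then $\Sigma$ carries at least one symmetric closed characteristic, at least four asymmetric ones of even index, and at least four asymmetric ones of odd index. One of the asymmetric ones satisfies $0<\Delta<1$.
\end{Th}

We do not prove (\ref{conj}) for $n\ge10$, nor for degenerate $\Sigma$. Remark \ref{limit} shows where our argument stops.

We outline the proof. Assume that $\J(\Sigma)$ is finite.

$1^\circ$ A discrete action functional assigns to each $t>0$ a symmetric open cone in a Euclidean space, whose topology changes only when $t$ is a period. We show that two of its invariants are bounded in $t$: its total Betti number, and the dimension $\ell(t)$ of the torsion in its $\Z_2$-equivariant cohomology.

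$2^\circ$ Smith theory for large primes and a common index jump argument show that all mean indices are positive and that the Morse type numbers are eventually $2$-periodic.

$3^\circ$ Modulo $\pm1$, the half-period shift fixes both the doubled loops and the antiperiodic ones. This gives an inequality for $\ell(2t)-\ell(t)$. Since $\ell$ is bounded, it forces the symmetric orbits by themselves to have eventually $2$-periodic Morse type numbers, and to satisfy $\Delta\ge2$.

$4^\circ$ If ${}^{\#}\J(\Sigma)<n$, the Morse inequalities produce an orbit with $\Delta<1$. By $3^\circ$ it is asymmetric. By $2^\circ$ and $3^\circ$, the asymmetric pairs of either parity then cover all large integers of that parity a constant number of times, and this number exceeds one. A single pair cannot do so.

In \S2 we prove the facts on index sequences that we need. Step $1^\circ$ is carried out in \S3, and steps $2^\circ$--$4^\circ$ in \S4. The idea of playing a Smith inequality against an a priori bound is due to E. Shelukhin \cite{Sh}. It was combined with index recurrence for Reeb flows in \cite{CGG1}, and was developed with generating functions by S. Allais \cite{Al}.

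\section{Iteration theory of the index.}

From now on $\Sigma$ is a non-degenerate star-shaped hypersurface and $\J=\J(\Sigma)$ is finite. A {\bf period} is a number $kT(\gamma)$ with $\gamma\in\J$ and $k\in\N=\{1,2,\dots\}$. All other positive numbers are called {\bf regular}. We write $[a]$ and $\{a\}$ for the integer and fractional parts of $a$.

\subsection{The iteration formula and the Morse inequalities.}

By Theorem 8.3.1 of \cite{Lo}, for each $\gamma\in\J$ there are an integer $r$ and irrational numbers $\theta_1,\dots,\theta_d$, $0\le d\le n-1$, such that
\begin{equation}\label{iter}
\mu(\gamma^k)=kr+\sum_{j=1}^d(2[k\theta_j]+1)=k\Delta(\gamma)+f(k\theta),
\qquad f(\xi)=\sum_{j=1}^d(1-2\{\xi_j\}).
\end{equation}
The iterate $\gamma^k$ is {\bf good} if $\mu(\gamma^k)-\mu(\gamma)$ is even. If $r$ is even, all iterates are good and we put $e(\gamma)=1$. If $r$ is odd, exactly the odd iterates are good and we put $e(\gamma)=0$. Define
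$$ \sigma(\gamma)=(-1)^{\mu(\gamma)-n-1},\qquad
\nu(\gamma)=\frac{1+e(\gamma)}{\Delta(\gamma)}\quad\mbox{if }\Delta(\gamma)>0. $$
For $\Or\subset\J$, let $M_j(\Or)$ be the number of good iterates of elements of $\Or$ with index $j$. Thus $\nu(\gamma)$ is the mean value of $M_j(\{\gamma\})$ over the positive integers $j$ with the parity of $\mu(\gamma)$.

The good iterates generate a complex over $\Q$, graded by $\mu$, whose homology is $\Q$ in the degrees $n+1,n+3,\dots$ and zero otherwise (cf.\ \cite{GK} and \S3 of \cite{GG}). Suppose all mean indices are positive. Then the $M_j(\J)$ are bounded and vanish for $j\ll0$, and
\begin{equation}\label{morse}
\sum_jM_j(\J)q^j=\frac{q^{n+1}}{1-q^2}+(1+q)\sum_jU_jq^j,\qquad 0\le U_j\le M_{j+1}(\J).
\end{equation}
Here $U_j$ is the rank of the differential from degree $j+1$ to degree $j$. The identity in the next lemma is the resonance identity of C. Viterbo \cite{Vi}.

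\begin{Lemma}\label{count}
Suppose $\Delta(\gamma)>0$ for all $\gamma\in\J$. Then $\sum_{\gamma}\sigma(\gamma)\nu(\gamma)=1$. If moreover ${}^{\#}\J<n$, then some $\gamma\in\J$ has $\sigma(\gamma)=-1$ and $\Delta(\gamma)<1$.
\end{Lemma}

\begin{proof}
The bounded sequence $f(k\theta)$ has mean zero, both over all $k$ and over the odd $k$. Hence, as $s\to0^+$,
$$ \sum_{\gamma^k\ {\rm good}}\exp(-s\mu(\gamma^k))
=\sum_{\gamma^k\ {\rm good}}\exp(-sk\Delta(\gamma))+o(1)
=\frac{\nu(\gamma)}{2s}-\frac{e(\gamma)}2+o(1) $$
for each fixed $\gamma$. Put $q=-\exp(-s)$ in (\ref{morse}) and multiply by $(-1)^{n+1}$. We get
$$ (1-\exp(-s))\sum_j(-1)^{j-n-1}U_j\exp(-sj)
=\frac{\sum\sigma\nu-1}{2s}+\frac{n-\sum\sigma e}{2}+o(1). $$
The left side is bounded, so $\sum\sigma\nu=1$. Drop its negative terms and use $U_j\le M_{j+1}(\J)$. Its upper limit is then at most $\frac12\sum_{\sigma=-1}\nu$. Therefore
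$$ n\le\sum_{\sigma(\gamma)=1}e(\gamma)+\sum_{\sigma(\gamma)=-1}(\nu(\gamma)-e(\gamma)). $$
If ${}^{\#}\J<n$, a term of the last sum exceeds $1$. For either value of $e(\gamma)$ this means $\Delta(\gamma)<1$.
\end{proof}

\subsection{Index jumps and periodic Morse type numbers.}

For $\Or\subset\J$ and $0\le a<b$ put
$$ M_{\Or}(a,b)=\sum q^{\mu(\gamma^k)}, $$
where the sum is over the good iterates with $\gamma\in\Or$ and $a<kT(\gamma)<b$. We call the numbers $\Delta(\gamma)/T(\gamma)$ the {\bf slopes}, and denote by $\Or_\rho$ the set of elements of $\Or$ with slope $\rho$. Fix $\eta>0$ smaller than all periods. We use the following form of the common index jump theorem of \cite{LZ}, in which the periods are matched as in \cite{CGG1}.

\begin{Lemma}\label{jump}
Let $L>\eta$ be regular. Every sufficiently long interval in $(0,\infty)$ contains an interval $[\tau,\tau+L]$ with the following properties. The numbers $\tau+\eta$ and $\tau+L$ are regular, and for each slope $\rho$ there is an integer $d_\rho$ with $|d_\rho-\rho\tau|<1/2$ and
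$$ M_{\Or_\rho}(\tau+\eta,\tau+L)=q^{d_\rho}M_{\Or_\rho}(0,L)\qquad\mbox{for all }\Or\subset\J. $$
\end{Lemma}

\begin{proof}
Let $\ve>0$. Consider the linear flow on a torus with the frequencies $1/(2T(\gamma))$ and $\theta_j(\gamma)/T(\gamma)$. It returns to each neighborhood of $0$ at a relatively dense set of times. So for a relatively dense set of $\tau>0$ there are even $k_\gamma\in\N$ such that $|k_\gamma T(\gamma)-\tau|<\ve$ and each $k_\gamma\theta_j(\gamma)$ is within $\ve$ of an integer.

Let $\ve$ be small. Then $\tau+\eta$ and $\tau+L$ are regular, and the iterates with period between them are the $\gamma^{k_\gamma+k}$ with $0<kT(\gamma)<L$. Such an iterate is good if and only if $\gamma^k$ is. By (\ref{iter}), $\mu(\gamma^{k_\gamma+k})-\mu(\gamma^k)$ is an integer within $(2n+|\rho|)\ve<1/2$ of $\rho\tau$, where $\rho$ is the slope of $\gamma$. It therefore depends only on $\rho$.
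\end{proof}

For a Laurent polynomial $P$, let $\|P\|$ be the sum of the absolute values of its coefficients. Call $\Or$ {\bf balanced} if there is a constant $B$ such that, for every $R>0$, some interval $J\subset(R,\infty)$ of length at least $R$ satisfies
$$ \|(1-q^2)M_{\Or}(a,b)\|\le B\qquad\mbox{for all regular }a<b\mbox{ in }J. $$

\begin{Lemma}\label{bal}
Let $\Or$ be balanced. Then $\Delta(\gamma)\ne0$ for all $\gamma\in\Or$. If these mean indices are all positive, then $M_j(\Or)=M_{j+2}(\Or)$ for all large $j$.
\end{Lemma}

\begin{proof}
Fix $L$ and apply Lemma \ref{jump} in $J$ with $R$ large. The polynomials $q^{d_\rho}(1-q^2)M_{\Or_\rho}(0,L)$ of different slopes then have no monomial in common. Hence
$$ \sum_\rho\|(1-q^2)M_{\Or_\rho}(0,L)\|\le B\qquad\mbox{for every regular }L>\eta. $$
The polynomials $M_{\Or_0}(0,L)$ lie in a fixed finite dimensional space, on which multiplication by $1-q^2$ is injective. They are thus bounded as $L\to\infty$, and so $\Or_0=\emptyset$. If all slopes are positive, letting $L\to\infty$ gives $\sum_j|M_{j+2}(\Or)-M_j(\Or)|\le B$.
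\end{proof}

\begin{Lemma}\label{single}
Suppose $\Delta(\gamma)>0$ and $M_j(\{\gamma\})=M_{j+2}(\{\gamma\})$ for all large $j$. Then $\nu(\gamma)=1$.
\end{Lemma}

\begin{proof}
For large $j$ with the parity of $\mu(\gamma)$ we have $M_j(\{\gamma\})=\nu(\gamma)$. So $\nu=\nu(\gamma)$ is a positive integer and $\Delta=\Delta(\gamma)$ is rational. We claim that $f(k\theta)=0$ whenever $\gamma^k$ is good. We may assume $d>0$.

Choose an even $K\in\N$ such that $K\Delta\in2\Z$ and the closure $\T$ of $\{k'\theta\mid k'\in K\N\}$ in $(\R/\Z)^d$ is connected. Each coordinate $\xi_i$ is a non-trivial character of the torus $\T$. Let ${\cal K}=\Z$ if $e(\gamma)=1$, and ${\cal K}=2\Z+1$ otherwise. For $k\in{\cal K}$ put
$$ \mu_\xi(k)=k\Delta+f(\xi+k\theta),\qquad
W_k=\{\xi\in\T\mid \xi_i+k\theta_i=0\mbox{ for some }i\}. $$
At the points $\xi=k'\theta$ with $k'\in K\N$ large, which are dense in $\T$, we have $\mu_\xi(k)=\mu(\gamma^{k+k'})-k'\Delta$. Thus $\xi\mapsto\mu_\xi(k)$ is locally constant off $W_k$, and its values there are integers with the parity of $\mu(\gamma)$. For each $j$ of this parity it also follows that
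\begin{equation}\label{exact}
{}^{\#}\{k\in{\cal K}\mid\mu_\xi(k)=j\}=\nu,
\end{equation}
provided $\xi$ avoids the finitely many $W_k$ with $|k\Delta-j|\le n$.

If $k\ne k_0$, then $W_k$ and $W_{k_0}$ share no piece of hypersurface. Indeed, suppose $\{\xi_i+k_0\theta_i=0\}$ and $\{\xi_l+k\theta_l=0\}$ share one. Then $u\xi_i=v\xi_l$ on $\T$ for some non-zero integers $u,v$. Hence $u\theta_i-v\theta_l\in\Q$ and $uk_0\theta_i-vk\theta_l\in\Z$. This gives $(k_0-k)u\theta_i\in\Q$, so $k=k_0$.

Suppose $\mu_\xi(k_0)$ is not constant on $\T\setminus W_{k_0}$. Then it takes different values $j,j'$ on the two sides of some piece of $W_{k_0}$. Cross this piece at a generic point. No other term relevant to (\ref{exact}) changes, so the left side of (\ref{exact}) changes by one, a contradiction. Thus $f(\xi+k_0\theta)$ is constant off $W_{k_0}$, and equals its mean over $\T$, which is zero. Since $0\notin W_{k_0}$ for $k_0>0$, the claim follows.

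Consequently $\Delta=\mu(\gamma)\in\N$. If $e(\gamma)=1$, then $\Delta=\mu(\gamma^2)-\mu(\gamma)$ is even. In both cases $\nu\le1$.
\end{proof}

\section{Variational properties of closed characteristics.}

In the rest of the paper we assume also that $\Sigma=-\Sigma$, so that $H$ is even. By uniqueness of solutions, a symmetric $\gamma$ satisfies $\gamma(t+T(\gamma)/2)=-\gamma(t)$, while an asymmetric $\gamma$ is disjoint from $-\gamma$ (cf.\ Lemma 4.2 of \cite{LLZ}). The orbits $\gamma$ and $-\gamma$ have the same period and the same index sequence.

\subsection{Even homogeneous functions.}

Let $E$ be a Euclidean space with projective space $P(E)$, and let $F:E\to\R$ be even, positively $2$-homogeneous and $C^1$. Put
$$ N(F)=\{F<0\}\subset E, $$
and let $Z(F)\subset P(E)$ be its image. We call $F$ {\bf regular} if $0$ is its only critical point. By Euler's identity, $0$ is then a regular value of $F$ on the unit sphere. So along a $C^1$-continuous path of regular functions the pair $(E,N(F))$ does not change, up to a homeomorphism commuting with $G=\{\pm1\}$. For regular $F$ we may also replace $N(F)$ by the compact manifold with boundary $\{F\le0,\ |z|=1\}$.

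Write $H_G^*({\rm pt};\F_2)=\F_2[w]$ and $A(F)=H^*_G(E,N(F);\F_2)$. Let $\kappa(F)$ be the rank of the restriction $H^*(P(E);\F_2)\to H^*(Z(F);\F_2)$, and let $\ell(F)$ be the dimension of its cokernel. Thus $\kappa(F)$ is the least $j$ with $w^j=0$ on $Z(F)$, and
\begin{equation}\label{dims}
\begin{aligned}
\dim H^*(Z(F);\F_2)&=\kappa(F)+\ell(F),\\
\dim H^*(P(E),Z(F);\F_2)&=\dim E-\kappa(F)+\ell(F).
\end{aligned}
\end{equation}
Restriction to the origin maps $A(F)$ onto $w^{\kappa(F)}\F_2[w]$. Its kernel is the torsion submodule of $A(F)$, and is isomorphic to the above cokernel.

We need two standard facts (cf.\ \cite{Giv}).

(F1) The inclusion $N(F\oplus F')\subset(N(F)\times E')\cup(E\times N(F'))$ is an equivariant homotopy equivalence. Indeed, cover both sides by the open sets $\{F<0\}$ and $\{F'<0\}$. On both sides these retract onto $N(F)$ and $N(F')$ by scaling the other variable, and they intersect in $N(F)\times N(F')$. We thus have natural associative cross products $A(F)\otimes A(F')\to A(F\oplus F')$. By the Thom isomorphism, adding a non-degenerate quadratic form of index $i$ shifts all degrees by $i$. It adds $i$ to $\kappa$ and leaves $\ell$ unchanged.

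(F2) For regular $F$ we have $\kappa(F)+\kappa(-F)\ge\dim E$. Indeed, the closures of $Z(F)$ and $Z(-F)$ cover $P(E)$, so $w^{\kappa(F)+\kappa(-F)}$ vanishes on $P(E)$.

\subsection{The discrete action functional.}

We use the broken trajectories of M. Chaperon \cite{Ch}. The vector field in (\ref{ham}) is globally Lipschitz. Hence there is $\delta>0$ such that, for $|s|\le\delta$, the relation $(X,Y)=\varphi^s(x,y)$ is equivalent to
$$ X-x=\partial_yS_s(X,y),\qquad Y-y=-\partial_XS_s(X,y). $$
Here $S_s$ is even and positively $2$-homogeneous. It is $C^1$ in $(s,X,y)$ and smooth for $(X,y)\ne0$. Moreover $S_0=0$, and $\partial_sS_s(X,y)=H(X,Y)>0$ for $(X,y)\ne0$.

For ${\bf s}=(s_1,\dots,s_m)\in[-\delta,\delta]^m$ define on $E_m=(\R^{2n})^m$
\begin{equation}\label{F}
F_{\bf s}(z)=\sum_{j=1}^m\Big(\langle y_j,x_{j+1}-x_j\rangle-S_{s_j}(x_{j+1},y_j)\Big),\qquad x_{m+1}=x_1.
\end{equation}
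Define $F^-_{\bf s}$ by the same formula with $x_{m+1}=-x_1$. Let $t=\sum s_j$ be the total time. The critical points of $F_{\bf s}$ are the sequences $z_j=(x_j,y_j)$ with $z_{j+1}=\varphi^{s_j}(z_j)$ and $\varphi^t(z_1)=z_1$. For $F^-_{\bf s}$ the last condition becomes $\varphi^t(z_1)=-z_1$. When all $s_j$ equal $t/m$ we write $F_{t,m}$ and $F^-_{t,m}$.

\begin{Lemma}\label{inv}
{\rm (i)} If $F_{\bf s}$ is regular, then its cohomology groups, with degrees lowered by $nm$, depend only on the total time. The same holds for $F^-_{\bf s}$.

{\rm (ii)} If the total time is positive and small, then $F_{\bf s}$ is homotopic through regular functions to a quadratic form of index $n(m+1)$.

{\rm (iii)} For regular $t$ we have $\kappa(F_{t,m})+\kappa(F_{-t,m})\ge2nm$.
\end{Lemma}

\begin{proof}
(i) The vectors ${\bf s}$ of given length and total time form a convex set. It remains to append a step $s_{m+1}=0$. Write the new variable as $x_{m+1}=\pm x_1+\xi$, so that the new term is $-\langle y_{m+1},\xi\rangle$. In the $m$-th term replace $\xi$ by $u\xi$, $0\le u\le1$. Critical points have $\xi=0$, so all these functions are regular. At $u=0$ we get the direct sum of the old function and a non-degenerate quadratic form of index $n$.

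(ii) Make the steps equal, and deform $H$ linearly to $|z|^2/2$. The short time flows have no fixed point except $0$. The form $\sum\langle y_j,x_{j+1}-x_j\rangle$ has index $n(m-1)$ and nullity $2n$, and we subtract from it a positive definite form which can be made arbitrarily small.

(iii) Put $U(x,y)=(y,-x)$. Applying $U$ to each $z_j$ and reversing their order turns $-F_{t,m}$ into the function $F_{-t,m}$ of the Hamiltonian $H\circ U^{-1}$. Join $U$ to the identity by unitary maps and use (F2).
\end{proof}

For regular $t$ we can now define, independently of $m$,
$$ \kappa(t)=\kappa(F_{t,m})-nm,\qquad \ell(t)=\ell(F_{t,m}). $$
For a field $\F$ we also put
$$ P_t=\sum_j\dim H^{j+nm}(E_m,N(F_{t,m});\F)\,q^j. $$
We define $\kappa^-(t)$ and $\ell^-(t)$ in the same way from $F^-_{t,m}$, whenever this function is regular. All these quantities are locally constant in $t$.

\begin{Lemma}\label{handle}
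Let ${\bf s}$ move linearly in $[0,\delta]^m$, with all components strictly increasing. The homotopy type of $N(F_{\bf s})$ changes only when the total time crosses a period $t_0$. There one attaches, for each iterate $\gamma^k$ of period $t_0$, a disk bundle of rank $nm+\mu(\gamma^k)-1$ over the circle $\gamma$. For $F^-_{\bf s}$ one attaches a disk bundle over $\gamma$ for each symmetric $\gamma$ such that the total time is an odd multiple of $T(\gamma)/2$. These attachments are equivariant under $G$.

For $F_{t,m}$ they are also equivariant under cyclic shifts. If $2k$ divides $m$, the bundle of $\gamma^k$ is orientable if and only if $\gamma^k$ is good.
\end{Lemma}

\begin{proof}
On the unit sphere, $F_{\bf s}$ has negative derivative with respect to the total time. The sets in question are therefore sublevel sets of the $C^1$ function which assigns to $z$ the total time at which $F_{\bf s}(z)=0$. Its critical points are those of the functions $F_{\bf s}$ on the sphere. They form the stated circles, parametrized by $z_1$. Near them the function is smooth, and its Hessian is a positive multiple of that of $F_{\bf s}$.

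Since $\Sigma$ is non-degenerate, the kernel of the Hessian of $F_{\bf s}$ is spanned by the radial direction and the direction of the circle. So Morse--Bott theory applies, and likewise for $F^-_{\bf s}$. The Morse index of (\ref{F}) is $nm$ plus the lower semicontinuous Conley--Zehnder index of the linearized flow (\cite{RS}, \cite{Ma}). By homogeneity, that flow is the sum of the linearized Reeb flow on the contact planes and the identity on a plane. The latter contributes $-1$.

For the last assertion, pull the negative bundle back to the universal cover $\R$ of $\gamma$ and orient it. The cyclic shift $c$ by one step is a bundle automorphism covering the translation by $t_0/m$. As $m/k$ is even, $c^{m/k}$ preserves the orientation. It covers the deck translation by $T(\gamma)$. The monodromy of the orientation is therefore the determinant of $c^{m/k}$ on one negative space. This map is orthogonal, and its fixed space is the negative space of $\gamma$ with $m/k$ steps. The determinant is thus $(-1)^{n(m-m/k)+\mu(\gamma^k)-\mu(\gamma)}=(-1)^{\mu(\gamma^k)-\mu(\gamma)}$.
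\end{proof}

\subsection{Two uniform bounds.}

The first bound is an elementary counterpart of the vanishing theorem for filtered symplectic homology in \cite{GS}.

\begin{Lemma}\label{betti}
There is a constant $C$ such that, for every regular $t$ and every field,

{\rm (i)} $\|P_t\|\le C$, and each exponent in $P_t$ is within $C$ of $\rho t$ for some slope $\rho$;

{\rm (ii)} $\kappa(t')>\kappa(t)$ for some regular $t'\in(t,t+C)$.
\end{Lemma}

\begin{proof}
Use the coordinates $\zeta_j=(x_{j+1},y_j)$, and put $Q(z)=\sum\langle y_j,x_{j+1}-x_j\rangle$. Choose $\lambda>0$ with $S_\delta(\zeta)\ge\lambda|\zeta|^2$. Fix a smooth $\beta:[0,1]\to\R^{2n}$ which vanishes near the endpoints and satisfies $\int_\beta y\,dx=2$. For $m>m_0$ define $v\in E_m$ by $\zeta_j=\beta(j/m_0)$ for $j\le m_0$, and $\zeta_j=0$ otherwise. As $m_0\to\infty$ we have $Q(v)\to2$ and $|\nabla Q(v)|^2=O(1/m_0)$. Fix $m_0$ so large that $Q(v)\ge1$, $|\nabla Q(v)|^2\le2\lambda$, and $\nabla Q(v)$ involves only $\zeta_1,\dots,\zeta_{m_0}$. This choice does not depend on $t$ or $m$.

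Choose ${\bf s}\in[0,\delta)^m$ with total time $t$ and $s_1=\dots=s_{m_0}=0$. Obtain ${\bf s}'$ by raising these $m_0$ steps to $\delta$ and the others slightly, so that its total time $t'$ is regular and $t'<t+m_0\delta+1$. For $u\in\R$,
$$ Q(z+uv)=Q(z)+u\langle\nabla Q(v),z+uv\rangle-u^2Q(v). $$
Let $a$ be the norm of the part $(\zeta_1,\dots,\zeta_{m_0})$ of $z+uv$. Then
\begin{equation}\label{susp}
F_{{\bf s}'}(z+uv)\le F_{\bf s}(z)+|u|\sqrt{2\lambda}\,a-\lambda a^2-u^2\le F_{\bf s}(z)-\frac{u^2}2.
\end{equation}
So the segments from $z$ to $v$ contract $N(F_{\bf s})$ inside $N(F_{{\bf s}'})$. It follows that $H_*(N(F_{{\bf s}'}),N(F_{\bf s}))$ maps onto $H_*(E_m,N(F_{\bf s}))$. The number of iterates with period in $(t,t')$ is bounded independently of $t$. Now (i) follows from Lemma \ref{handle} and (\ref{iter}).

By (\ref{susp}), $(z,u)\mapsto z+uv$ is an odd map from $N(F_{\bf s}\oplus(-u^2/2))$ to $N(F_{{\bf s}'})$. By (F1) this gives (ii).
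\end{proof}

The second bound adapts the product argument by which the lengths of finite bars are bounded in \cite{Sh} and \cite{Al}.

\begin{Lemma}\label{tors}
The function $\ell(t)$ is bounded on the set of regular $t$.
\end{Lemma}

\begin{proof}
We show that $w^{5n}$ annihilates the torsion of $A(F_{t,m})$. This suffices. Indeed, the torsion is a quotient of $H^*(Z(F_{t,m});\F_2)$, so by the Gysin sequence it has at most $\dim H^*(N(F_{t,m});\F_2)\le C+1$ generators. Hence $\ell(t)\le5n(C+1)$.

Choose a small $\ve>0$ such that $[t-\ve,t+\ve]$ contains no period. Take three blocks of $m$ equal steps, with total times $t$, $\ve-t$ and $t$, and insert a step of length zero after each block. Let $F$ be the resulting function (\ref{F}). Its total time is $t+\ve$, so $A(F)$ is $A(F_{t,m})$ up to a shift. We can write
$$ F=f_1+f_2+f_3+\langle p_1,a_2-b_1\rangle+\langle p_2,a_3-b_2\rangle+\langle p_3,a_1-b_3\rangle. $$
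Here $f_i$ is the sum of the terms of the $i$-th block, $a_i$ and $b_i$ are its first and last $x$-variables, and the $p_i$ are the $y$-variables of the inserted steps. Let $F_i$ be the restriction of $f_i$ to $\{a_i=b_i\}$, so that $F_1=F_3=F_{t,m}$ and $F_2=F_{\ve-t,m}$. On three linear subspaces $F$ splits:
$$ \begin{array}{ll}
V_3=\{a_3=b_3,\ p_2=p_3\},& F|_{V_3}=F_{12}\oplus F_3,\\
V_1=\{a_1=b_1,\ p_1=p_3\},& F|_{V_1}=F_1\oplus F_{23},\\
V_0=\{a_i=b_i,\ p_i=0\ \mbox{for all }i\},\quad& F|_{V_0}=F_1\oplus F_2\oplus F_3.
\end{array} $$
The functions $F_{12}$ and $F_{23}$ are of the form (\ref{F}), with $2m+2$ steps and total time $\ve$. By Lemma \ref{inv}(ii), $A(F_{12})$ and $A(F_{23})$ are freely generated by Thom classes $g_{12}$ and $g_{23}$ of degree $n(2m+3)$.

Let $\alpha\in A(F)$ be torsion. By the Thom isomorphism,
$$ \alpha|_{V_3}=g_{12}\times\alpha_3,\qquad \alpha|_{V_1}=\alpha_1\times g_{23}, $$
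with torsion classes $\alpha_i\in A(F_i)$. Let $g'_{12}\in A(F_1\oplus F_2)$ and $g'_{23}\in A(F_2\oplus F_3)$ be the restrictions of the Thom classes. Since $V_0\subset V_1\cap V_3$,
\begin{equation}\label{assoc}
g'_{12}\times\alpha_3=\alpha_1\times g'_{23}.
\end{equation}

Put $\kappa_i=\kappa(F_i)$ for $i=1,2$. We use a construction of C.-T. Yang \cite{Ya}. Take a mod $2$ cycle in $N(F_i)/G$ on which $w^{\kappa_i-1}$ is non-zero, and lift it to a chain $c_{\kappa_i-1}$ in $N(F_i)$. Let $\iota$ be the antipodal map. We can solve $\partial c_j=(1+\iota)c_{j-1}$ successively, and $c_0$ has augmentation $1$. Coning these chains to the origin gives an equivariant chain map $h_i$ from the cellular complex of $(D^{\kappa_i},S^{\kappa_i-1})$ to the singular complex of $(E_m,N(F_i))$. It sends the center to the origin.

The equivariant cohomology of $(D^{\kappa_i},S^{\kappa_i-1})$ is free over $\F_2[w]$, so $h_1^*\alpha_1=0$. Restricting to the origin shows that $(h_1\otimes h_2)^*g'_{12}$ is $w^D$ times the Thom class, where
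$$ D=n(2m+3)-\kappa_1-\kappa_2\le3n $$
by Lemma \ref{inv}(iii). Pulling back (\ref{assoc}) by $h_1\otimes h_2\otimes{\rm id}$, we obtain $w^D\alpha_3=0$. Thus $w^{3n}\alpha$ restricts to zero on $V_3$. Finally, $V_3$ has codimension $2n$, and restriction to $V_3$ followed by the Gysin push-forward is multiplication by the Euler class $w^{2n}$. Therefore $w^{5n}\alpha=0$.
\end{proof}

\section{Proof of the main results.}

We recall the Smith inequality (cf.\ Chapters III and VII of \cite{Br}). Let $\Z_p$, $p$ prime, act on a finite dimensional compact pair $(X,Y)$ whose cohomology over $\F_p$ is finite dimensional. Then
\begin{equation}\label{smith}
\dim H^*(X^{\Z_p},Y^{\Z_p};\F_p)\le\dim H^*(X,Y;\F_p).
\end{equation}
If equality holds, then $H^*_{\Z_p}(X,Y;\F_p)\cong H^*(X,Y;\F_p)\otimes H^*(B\Z_p;\F_p)$ as graded modules over $H^*(B\Z_p;\F_p)$.

We first treat all closed characteristics together. The absence of negative mean indices in the next proposition is also proved in \cite{CGG2}.

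\begin{Prop}\label{all}
We have $\Delta(\gamma)>0$ for all $\gamma\in\J$, and $M_j(\J)=M_{j+2}(\J)$ for all large $j$.
\end{Prop}

\begin{proof}
Let $p$ be an odd prime, and use coefficients in $\F_p$. If $p$ divides $m$, the shift by $m/p$ steps generates a $\Z_p$-action on $E_m$. On its fixed space, $F_{t,m}$ equals $pF_{t/p,m/p}$. So (\ref{smith}) gives $\|P_{t/p}\|\le\|P_t\|$ for regular $t$. By Lemma \ref{betti}, $\|P_t\|$ attains its maximum on an open interval $I$ of regular numbers. It then takes this value at every regular point of $p^iI$, for all $i\ge0$.

Since $\J$ is finite, there is $c_0>0$ such that each interval of length $1$ in $(0,\infty)$ contains an open interval of length $c_0$ without periods. For large $i$ choose such an interval $J'\subset p^iI$, and put $J=pJ'$. For regular $t\in J$ we have equality in (\ref{smith}). An iterate $\gamma^k$ with period in $J$ has $p\nmid k$, so $\Z_p$ acts freely on its circle.

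Choose $m$ large and divisible by $p$ and by all these $2k$, and write $N_t=N(F_{t,m})$. Let $a<b$ be regular points of $J$ with exactly one period between them. By Lemma \ref{handle}, $H^*_{\Z_p}(N_b,N_a)$ has the Poincar\'e polynomial $q^{nm-1}(1+q)M_\J(a,b)$. Here we use that passing to a quotient of odd order does not affect orientability. The free module $H^*_{\Z_p}(E_m,N_b)$ has no non-zero finite dimensional submodule. So the sequence of the triple splits into short exact sequences
$$ 0\to H^*_{\Z_p}(E_m,N_b)\to H^*_{\Z_p}(E_m,N_a)\to H^*_{\Z_p}(N_b,N_a)\to0. $$
The Poincar\'e series of $B\Z_p$ is $1/(1-q)$. Summing over consecutive periods, we obtain
\begin{equation}\label{move}
P_a-P_b=q^{-1}(1-q^2)M_\J(a,b)\qquad\mbox{for all regular }a<b\mbox{ in }J.
\end{equation}
The interval $J$ has length $pc_0$ and lies arbitrarily far out, while $C$ does not depend on $p$. Hence $\J$ is balanced, with $B=2C$.

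By Lemma \ref{bal} it remains to exclude a slope $\rho<0$. For such a slope, the highest exponent $j_0$ of $M_{\J_\rho}(0,L)$ is independent of $L$ for large $L$. Apply (\ref{move}) with $a=\tau+\eta$ and $b=\tau+L$ from Lemma \ref{jump}, where $\tau$ is large compared with $L$. The right side has a negative coefficient at the exponent $d_\rho+j_0+1$. So this exponent occurs in $P_b$. By Lemma \ref{betti}(i), some slope $\rho'$ satisfies
$$ |\rho\tau-\rho'(\tau+L)|\le C+|j_0|+2. $$
This fails for $\rho'=\rho$ if $L$ is large, and for $\rho'\ne\rho$ if $\tau$ is then taken large.
\end{proof}

Next we separate the symmetric closed characteristics from the others. Denote their set by $\Sy$.

\begin{Lemma}\label{double}
If $2t$ is regular, then
$$ \ell(2t)\ge\ell(t)+\ell^-(t)+|\kappa(2t)-\kappa(t)-\kappa^-(t)|. $$
\end{Lemma}

\begin{proof}
Both $F_{t,m}$ and $F^-_{t,m}$ are regular. The shift by $m$ steps is an involution of $E_{2m}$. On its eigenspaces $E^+$ and $E^-$, the function $F_{2t,2m}$ equals $2F_{t,m}$ and $2F^-_{t,m}$ respectively. Its fixed set in $P(E_{2m})$ is the disjoint union of $P(E^+)$ and $P(E^-)$. Apply (\ref{smith}) with $p=2$, first to $Z(F_{2t,2m})$ and then to the pair $(P(E_{2m}),Z(F_{2t,2m}))$. By (\ref{dims}) we get
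$$ \ell(2t)\pm\kappa(2t)\ge\ell(t)+\ell^-(t)\pm(\kappa(t)+\kappa^-(t)) $$
for both signs.
\end{proof}

\begin{Prop}\label{sym}
The set $\Sy$ is not empty. Its elements have $e=1$ and a common value of $\sigma$, and $\sum_{\gamma\in\Sy}\nu(\gamma)=1$. Moreover $M_j(\Sy)=M_{j+2}(\Sy)$ for all large $j$.
\end{Prop}

\begin{proof}
By Lemma \ref{tors}, $\ell$ attains its maximum on an open interval $I$ of regular numbers, which we take bounded away from $0$. By Lemma \ref{double} and induction, $\ell$ takes this value at all regular points of $2^iI$, $i\ge0$. Hence
\begin{equation}\label{sat}
\ell^-(t)=0,\qquad \kappa(2t)=\kappa(t)+\kappa^-(t)\qquad\mbox{if }t\in2^iI\mbox{ and }2t\mbox{ is regular}.
\end{equation}

Let $t_0\in2^iI$ be an odd multiple of $T(\gamma)/2$ for exactly $c$ orbits $\gamma\in\Sy$. Take $a<t_0<b$ close to $t_0$. By Lemma \ref{handle}, $H^*(Z(F^-_{b,m}),Z(F^-_{a,m});\F_2)$ has dimension $2c$. By (\ref{sat}), the cohomology of both spaces is spanned by powers of $w$. So this dimension also equals $\kappa^-(b)-\kappa^-(a)$, and $\kappa^-$ jumps by $2c$ at $t_0$.

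We claim that the jump of $\kappa$ at any $t_0\in2^iI$ is twice the number of iterates $\gamma^k$, $\gamma\in\Sy$, of period $t_0$. For $i=0$ both numbers vanish. For $i>0$, by (\ref{sat}) the jump is the sum of the jumps of $\kappa$ and $\kappa^-$ at $t_0/2$. By induction the first accounts for the even $k$, and by the preceding paragraph the second accounts for the odd $k$. This proves the claim. With Lemma \ref{betti}(ii) it shows that $\Sy\ne\emptyset$.

Now let $t_0\in2^iI$ be the period of an iterate of an element of $\Sy$. Take $a<t_0<b$ close to $t_0$, and write $Z_t=Z(F_{t,m})$. The class $w^{nm+\kappa(a)}$ vanishes on $Z_a$, so it lifts to some $\alpha\in H^*(Z_b,Z_a;\F_2)$. We have
$$ w^{\kappa(b)-\kappa(a)-1}\alpha\ne0,\qquad \kappa(b)-\kappa(a)\ge2. $$
By Lemma \ref{handle}, the $\F_2[w]$-module $H^*(Z_b,Z_a;\F_2)$ is a sum of shifted cohomologies of circles. On each circle $w^2=0$. On the circle of an asymmetric pair even $w=0$, because its double cover is trivial. It follows that $\kappa(b)-\kappa(a)=2$, so exactly one iterate $\gamma^k$ with $\gamma\in\Sy$ has period $t_0$. Since $w\alpha\ne0$, the rank of its disk bundle is the degree of $\alpha$. That is,
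$$ \mu(\gamma^k)=\kappa(a)+1. $$

Thus, if the iterates of elements of $\Sy$ with period in $2^iI$ are listed by increasing period, their indices increase in steps of $2$. So these indices have one parity. For large $i$ this shows that $e=1$ and $\sigma$ is constant on $\Sy$. It also shows that $\Sy$ is balanced with $B=2$. The last assertion now follows from Lemma \ref{bal} and Proposition \ref{all}.

Finally, compare the first and last iterates of a fixed $\gamma\in\Sy$ in the list, and let $i\to\infty$. We find
$$ \frac{\Delta(\gamma)}{T(\gamma)}=2\sum_{\gamma'\in\Sy}\frac1{T(\gamma')}. $$
Hence $\sum_{\gamma\in\Sy}\nu(\gamma)=\sum_{\gamma\in\Sy}2/\Delta(\gamma)=1$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{main} and \ref{main2}]
Suppose ${}^{\#}\J<n$. Then $\J$ is finite, and all the above results apply. Choose one orbit from each asymmetric pair $\{\gamma,-\gamma\}$. Let $\As_+$ and $\As_-$ be the sets of chosen orbits with $\sigma=1$ and $\sigma=-1$ respectively, and put
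$$ \nu_\pm=\sum_{\gamma\in\As_\pm}\nu(\gamma). $$
Let $\sigma_0$ be the common value of $\sigma$ on $\Sy$. By Propositions \ref{all} and \ref{sym}, the identity of Lemma \ref{count} reads $\sigma_0+2\nu_+-2\nu_-=1$. Hence $\nu_+\ge\nu_-$.

By Lemma \ref{count} there is $\gamma_0$ with $\sigma(\gamma_0)=-1$ and $0<\Delta(\gamma_0)<1$. Then $\nu(\gamma_0)>1$, so $\gamma_0$ is asymmetric by Proposition \ref{sym}. Therefore
\begin{equation}\label{big}
\nu_+\ge\nu_->1.
\end{equation}
In particular neither $\As_+$ nor $\As_-$ is empty.

We have $M_j(\J)=M_j(\Sy)+2M_j(\As_+)+2M_j(\As_-)$, and the last two terms are supported on opposite parities of $j$. By Propositions \ref{all} and \ref{sym},
$$ M_j(\As_\pm)=M_{j+2}(\As_\pm)\qquad\mbox{for all large }j. $$
If $\As_+$ or $\As_-$ had only one element, Lemma \ref{single} would give $\nu_+=1$ or $\nu_-=1$, contrary to (\ref{big}). So each has at least two elements. Together with $\Sy\ne\emptyset$, this proves Theorem \ref{main2}. Finally,
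$$ {}^{\#}\J={}^{\#}\Sy+2\,{}^{\#}\As_++2\,{}^{\#}\As_-\ge9, $$
which proves Theorem \ref{main}.
\end{proof}

\begin{Rem}\label{limit}
Lemma \ref{single} has no analogue for two orbits. Let $\theta,\theta'>0$ be irrational numbers such that $1/\theta+1/\theta'=a$ is an even integer. The sequences $2[k\theta]+1$ and $2[k\theta']+1$ together take each large odd value exactly $a$ times. The sequences $2[2k\theta]-2[k\theta]$ and $2[2k\theta']-2[k\theta']$ together take each large even value exactly $a$ times. All four are of the form (\ref{iter}), and $a$ can be arbitrarily large. So the numerical constraints used above do not exclude a hypersurface with one symmetric orbit and four asymmetric pairs when $n\ge10$.
\end{Rem}

\end{document}
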